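\documentclass[11pt,twoside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Stability analysis on the honeycomb partition for Dirichlet eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Caffarelli and Lin conjectured that regular hexagons asymptotically minimize the sum of the first Dirichlet eigenvalues of the cells of a planar partition. We prove the local form of this conjecture: up to translations, the honeycomb is a strict local minimizer among all partitions, in a neighborhood whose size does not depend on the number of cells. The cells may be curved, nonconvex and irregular. The main tool is the translation variation, which reduces the sign of the second variation to two discrete Wirtinger inequalities. We also show, with no smallness assumption, that the honeycomb minimizes the largest eigenvalue among partitions into simply connected cells that avoid its vertices. The global conjecture is not settled here.
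\end{abstract}

\maketitle

\section{Introduction}
In this paper we study how a planar conducting body should be divided into many cells, with walls kept at temperature zero, so that on average the cells cool down as slowly as possible. The temperature $\theta$ in a cell $D$ satisfies
\begin{align*}
\begin{cases}
\theta_t-\Delta\theta=0\quad&\mbox{in $D$}\\
\theta=0\quad&\mbox{on $\partial D$,}
\end{cases}
\end{align*}
so its decay rate is the first Dirichlet eigenvalue
\[
\lambda_1(D):=\inf\Big\{\int_D|\nabla\varphi|^2dx:\ \varphi\in H^1_0(D),\ \int_D\varphi^2dx=1\Big\}.
\]
For a smooth bounded domain $\Omega\subset\R^2$, this leads to the optimal partition problem
\begin{align*}
\ell_k(\Omega):=\inf\Big\{\frac1k\sum_{i=1}^k\lambda_1(D_i):\ D_1,\dots,D_k\subset\Omega\mbox{ open and pairwise disjoint}\Big\}.
\end{align*}
Caffarelli-Lin \cite{CL} conjectured that
\begin{align}\label{conj}
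\lim_{k\to\infty}\frac{|\Omega|\,\ell_k(\Omega)}{k}=|P|\,\lambda_1(P),\qquad\mbox{where $P$ is a regular hexagon.}
\end{align}
There is a parallel conjecture for the largest of the eigenvalues, see Bonnaillie-No\"el-Helffer-Vial \cite{BHV}. Both are supported by numerical experiments, see \cite{BHV} and Bourdin-Bucur-Oudet \cite{BBO}.

The boundary of $\Omega$ is not expected to matter in \eqref{conj}, so it is natural to consider periodic partitions with an arbitrarily large period. Let $\mathcal P$ be the honeycomb, that is, the tiling of $\R^2$ by open regular hexagons of inradius $1$, and let $\lambda$ be their common first eigenvalue. We write $P\sim P'$ when two hexagons share an edge. Let $\Gamma$ be a sublattice of finite index $k$ in the lattice of translations of $\mathcal P$, so that the torus $\T:=\R^2/\Gamma$ contains $k$ hexagons. A \textit{$\Gamma$-periodic partition} is a family $(D_P)_{P\in\mathcal P}$ of pairwise disjoint, nonempty, bounded open sets with $D_{P+\gamma}=D_P+\gamma$ for $\gamma\in\Gamma$. Unless a range is indicated, sums over $P$ and over pairs $P\sim P'$ are taken modulo $\Gamma$.

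A basic question behind \eqref{conj} is whether the honeycomb is even a local minimizer when its walls are allowed to bend. We answer it as follows, where $B_\eps$ is the disk of radius $\eps$ centered at the origin.

\begin{theorem}\label{main}
There is an absolute constant $\eps\in(0,\frac1{50})$ with the following property. Let $\Gamma$ have any finite index $k$, and let $(D_P)$ be a $\Gamma$-periodic partition. Suppose that there are $\Gamma$-periodic vectors $\sigma_P\in\R^2$ such that
\begin{align}\label{close}
D_P\subset P+\sigma_P+B_\eps\quad\mbox{for all $P$},\qquad|\sigma_P-\sigma_{P'}|\le\eps\quad\mbox{for all $P\sim P'$}.
\end{align}
Then
\begin{align}\label{mainineq}
\frac1k\sum_P\lambda_1(D_P)\ge\lambda.
\end{align}
If equality holds, then there is $\tau\in\R^2$ such that every $D_P$ coincides with $P+\tau$ up to a set of measure zero.
\end{theorem}

No regularity, convexity or area condition is imposed on the cells. The vectors $\sigma_P$ may be large, provided that they vary slowly. Since $\eps$ does not depend on $k$, the theorem applies in the regime $k\to\infty$ of \eqref{conj}, and periodicity can be removed at the price of a boundary term.

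\begin{corollary}\label{finite}
Let $\F\subset\mathcal P$ be finite, and let $\F'$ consist of the hexagons outside $\F$ that share an edge with a member of $\F$. If $D_P\subset P+B_\eps$, $P\in\F$, are pairwise disjoint nonempty open sets, then
\[
\sum_{P\in\F}\lambda_1(D_P)\ge\lambda\,(\#\F-7\eps\,\#\F').
\]
The term $7\eps\,\#\F'$ can be dropped if all the sets $D_P$ lie in $\bigcup_{P\in\F}\overline P$.
\end{corollary}

The closest earlier results concern convex cells. Bucur-Fragal\`a-Velichkov-Verzini \cite{BFVV} reduced the conjecture for convex partitions to the polygonal Faber-Krahn inequality for polygons with few sides. That inequality, studied locally by Bogosel-Bucur \cite{BB}, has recently been proved by Wang \cite{Wang} and by Li \cite{Li}. The latter also derives sharp hexagonal bounds for periodic convex polygonal tilings. These arguments estimate the cells one at a time, and they need straight walls: a hexagon with one edge bent outward has a smaller value of $|D|\lambda_1(D)$ than the regular one. The neighboring cell cancels this gain to first order, and the difficulty is the sign of what remains. For general cells, the lower bounds known to us are the Faber-Krahn bound and its small improvements by Bourgain \cite{Bourgain} and Steinerberger \cite{St}. To our knowledge, local minimality of the honeycomb among general partitions was not known before, even on a fixed torus.

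Theorem \ref{main} rests on the sign of the second variation. Let $u$ be the function on $\R^2$ that equals, in each hexagon $P$, the positive first eigenfunction with $\int_Pu^2dx=1$. Let $\W$ be the space of $\Gamma$-periodic functions $v$ whose restrictions $v_P$ belong to $H^1(P)$. For such functions, derivatives and Sobolev norms are always computed hexagon by hexagon. When a wall moves, one cell gains what the other loses, so the shape derivatives of the eigenfunctions belong to
\[
\V:=\{v\in\W:\ v_P+v_{P'}=0\mbox{ on $\partial P\cap\partial P'$ whenever $P\sim P'$}\}.
\]
The second variation is governed by the form
\[
Q(v,w):=\int_\T(\nabla v\cdot\nabla w-\lambda vw)\,dx,\qquad Q(v):=Q(v,v).
\]

\begin{theorem}\label{stable}
If $v\in\V$ and $\int_Puv\,dx=0$ for every $P$, then $Q(v)\ge0$. Equality holds only if $v=t\cdot\nabla u$ for a constant vector $t$, that is, only for translations.
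\end{theorem}

Our approach comes from the work of Huang-Li-Li \cite{HLL} on thermal insulation. They compute second variations at the ball along fields that need not be normal, obtain exact identities from translations, and show that every other spherical harmonic is more stable than the translation mode. We use this idea twice. First, two translation derivatives of $u$ are positive in one twelfth of the hexagon. Dividing by them turns $Q$ into nonnegative integrals plus finite quadratic forms, in six variables around each center and in three variables around each vertex. These forms play the role of the spherical harmonic expansion, and translations are again their borderline mode. Only the fully symmetric mode of each hexagon needs a separate estimate. Second, slowly varying translations cost arbitrarily little when $k$ is large. We absorb them in a variation field which is not normal to the walls, and this makes $\eps$ independent of $k$.

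Theorem \ref{stable} also has a consequence that requires no closeness to the honeycomb.

\begin{theorem}\label{global}
Let $D_1,\dots,D_k$ be pairwise disjoint simply connected domains in $\T$, none of which contains a vertex of the honeycomb. Then $\max_i\lambda_1(D_i)\ge\lambda$.
\end{theorem}

The space $\V$ is a real form of the energy space of an Aharonov-Bohm operator with half-integer fluxes at the vertices, and our proof shows that the honeycomb is Courant sharp for this operator. The link between this property and minimality is due to Helffer-Hoffmann-Ostenhof-Terracini \cite{HHT} and Helffer-Hoffmann-Ostenhof \cite{HH}. See also Berkolaiko-Kuchment-Smilansky \cite{BKS} and Berkolaiko-Canzani-Cox-Marzuola \cite{BCCM}-\cite{BCCM2} for second variations of spectral partitions and for minimality within a homology class. What is new here is the verification of the property for the honeycomb.

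Last, we stress that we do not prove \eqref{conj}: a competitor far from the honeycomb is excluded only when Theorem \ref{global} applies, and then only for the largest eigenvalue. The constant $\eps$ comes from a compactness argument and we do not estimate it. Global honeycomb theorems are known for other energies, see Hales \cite{Hales} for the perimeter and Bucur-Fragal\`a \cite{BF} for the Cheeger constant.

The rest of the paper proceeds as follows. Section 2 collects formulas on the honeycomb, including the boundary conditions satisfied by the translation derivatives. In section 3 we compute the first and second variations along arbitrary vector fields. In section 4 we determine the sign of the second variation and prove Theorems \ref{stable} and \ref{global}. In section 5 we prove Theorem \ref{main} and Corollary \ref{finite}.

\section{Derivative formulas on the honeycomb}
We first fix some notation. The center of $P$ is $c_P$, and $P_0$ is the hexagon centered at the origin, placed so that one edge lies on the line $x_1=1$. Since $P$ is convex, $u\in H^2(P)$, and $u$ is smooth in $\overline P$ away from the vertices. On an open edge we have
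\begin{align}\label{g}
\nabla u=-g\nu,\qquad g>0,
\end{align}
where $\nu$ is the outer normal. By symmetry, $g$ is the same on both sides of the edge. Hence $\xi\cdot\nabla u\in\V$ for every smooth periodic field $\xi$, and Green's formula gives
\begin{align}\label{green}
Q(u,v)=-\sum_{P\sim P'}\int_{\partial P\cap\partial P'}g\,(v_P+v_{P'})\,ds\qquad\mbox{for $v\in\W$}.
\end{align}
In particular $Q(u,v)=0$ for $v\in\V$. We write $Q_U$ for the form $Q$ with the integral taken over a set $U$. The letter $C$ denotes absolute constants, which never depend on $\Gamma$.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(1)] The functions in $\V$ that vanish near all vertices and centers are dense in $\V$.
\item[(2)] If $a,v\in\V$, then $\int_\T(\partial_1v\,\partial_2a-\partial_2v\,\partial_1a)\,dx=0$.
\item[(3)] If $t_P\in\R^2$ is $\Gamma$-periodic and $\nu$ denotes a unit normal to $\partial P\cap\partial P'$, then
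\begin{align}\label{korn}
\sum_{P\sim P'}|t_P-t_{P'}|^2\le C\sum_{P\sim P'}\big((t_P-t_{P'})\cdot\nu\big)^2.
\end{align}
\end{itemize}
\end{lemma}
\begin{proof}
Truncation at the levels $\pm m$ preserves $\V$, so bounded functions are dense. Points have zero capacity, so (1) follows by multiplying a bounded function by cutoffs of small Dirichlet energy.

By (1) and a partition of unity, it suffices to prove (2) when $v$ is supported in a small disk which contains no vertex and meets at most one edge. Changing the signs of both $a$ and $v$ on one side of the edge produces $H^1$ functions in the disk and leaves the integrand unchanged. The integral of their Jacobian is zero.

For (3), let $\zeta$ be the continuous periodic field with $\zeta(c_P)=t_P$ that is affine on each equilateral triangle formed by three adjacent centers. The sides of such a triangle are normal to edges of the honeycomb, so the three numbers $(t_P-t_{P'})\cdot\nu$ determine the symmetric part of $D\zeta$ there. Now use the identity $2\int_\T|\mathrm{sym}\,D\zeta|^2=\int_\T|D\zeta|^2+\int_\T(\dv\zeta)^2$.
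\end{proof}

Let $K\subset P_0$ be the open triangle with vertices
\[
O=(0,0),\qquad M=(1,0),\qquad V=(1,1/\sqrt3).
\]
Twelve copies of $K$ tile $P_0$. We denote by $\Sigma:=OM\cup MV$ the union of the two legs of $K$. Up to constant factors, the derivatives of $u$ along and across the hypotenuse $OV$ are
\[
X:=-\sqrt3\,\partial_1u-\partial_2u,\qquad Y:=-\partial_1u+\sqrt3\,\partial_2u.
\]
Both solve $-\Delta w=\lambda w$ in $K$. The next proposition shows that their boundary conditions on the legs involve one and the same weight.

\begin{proposition}\label{translation}
We have $X>0$ on $\overline K\setminus\{O,V\}$ and $Y>0$ on $\overline K\setminus OV$. On $OV$ we have $\partial_\nu X=0$ and $Y=0$. There is a function $\kappa$, positive in the interior of each leg and locally bounded on $\Sigma\setminus\{O,V\}$, such that
\begin{align}\label{bc}
\partial_\nu X=-\frac{\kappa}{\sqrt3}\,X,\qquad\partial_\nu Y=\sqrt3\,\kappa\,Y\qquad\mbox{on $\Sigma$},
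\end{align}
where $\nu$ is the outer normal of $K$.
\end{proposition}
\begin{proof}
Let $n$ be a unit normal to a symmetry axis of $P_0$. In the half hexagon $P_0\cap\{x\cdot n>0\}$, the function $-\partial_nu\in H^1$ solves the eigenvalue equation. It vanishes on the axis, and by \eqref{g} it is nonnegative on the rest of the boundary. The first eigenvalue of the half hexagon exceeds $\lambda$, so the maximum principle gives $-\partial_nu>0$ inside. Taking $n=(\frac{\sqrt3}2,\frac12)$ and $n=(\frac12,-\frac{\sqrt3}2)$, and using \eqref{g} on $MV$, we obtain the signs of $X$ and $Y$. The conditions on $OV$ hold because $u$ is even across $OV$.

Taking $n=(0,1)$, we get $-\partial_2u>0$ in $K$, while $\partial_2u=0$ on both legs. By Hopf's lemma, $\partial_{22}u<0$ inside $OM$ and $\partial_{12}u>0$ inside $MV$. On $OM$ we have $\partial_{12}u=0$ and $\partial_\nu=-\partial_2$, so
\[
X=-\sqrt3\,\partial_1u,\quad Y=-\partial_1u,\quad\partial_\nu X=\partial_{22}u,\quad\partial_\nu Y=-\sqrt3\,\partial_{22}u.
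\]
On $MV$ we have $\partial_{22}u=0$, hence $\partial_{11}u=0$ by the equation, and $\partial_\nu=\partial_1$. Thus
\[
X=-\sqrt3\,\partial_1u,\quad Y=-\partial_1u,\quad\partial_\nu X=-\partial_{12}u,\quad\partial_\nu Y=\sqrt3\,\partial_{12}u.
\]
Hence \eqref{bc} holds with $\kappa=-\partial_{22}u/Y$ on $OM$ and $\kappa=\partial_{12}u/Y$ on $MV$.
\end{proof}

\begin{corollary}\label{picone}
Let $e,o\in H^1(K)$ vanish near $O$ and $V$, and let $o=0$ on $OV$. Then
\begin{align}
Q_K(e)&=\int_KX^2\Big|\nabla\frac eX\Big|^2dx-\frac1{\sqrt3}\int_\Sigma\kappa e^2ds,\label{pe}\\
Q_K(o)&\ge\int_KY^2\Big|\nabla\frac oY\Big|^2dx+\sqrt3\int_\Sigma\kappa o^2ds.\label{po}
\end{align}
\end{corollary}
\begin{proof}
Integrate Picone's identity $|\nabla e|^2=X^2|\nabla(e/X)|^2+\nabla(e^2/X)\cdot\nabla X$ and use Proposition \ref{translation}. This gives \eqref{pe}. The same computation gives equality in \eqref{po} if $o$ vanishes near $OV$. A general $o$ is an $H^1$ limit of such functions, all vanishing in fixed neighborhoods of $O$ and $V$, and \eqref{po} follows from Fatou's lemma.
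\end{proof}

The following lemma will handle the fully symmetric mode.

\begin{lemma}\label{sym}
There are $c_0,\Lambda>0$ such that
\[
12\,Q_K(z)+\Lambda\Big(12\int_Kuz\,dx\Big)^2\ge c_0\|z\|^2_{H^1(K)}\qquad\mbox{for all $z\in H^1(K)$}.
\]
\end{lemma}
\begin{proof}
We use two classical facts. The first nonzero Neumann eigenvalue of an equilateral triangle of side $a$ is $16\pi^2/(9a^2)$, see \cite{Pinsky}. The first Dirichlet eigenfunction of a planar domain satisfies the Payne-Rayner inequality $(\int u)^2\ge\frac{4\pi}\lambda\int u^2$, see \cite{PR}.

Suppose first that $\int_Kuz=0$, and let $\bar z$ be the mean of $z$. For any constant $b$ we have $(\int_Kz)^2\le\int_Kz^2\int_K(1-bu)^2$. Minimizing in $b$, and using the symmetry of $u$ and $|P_0|=2\sqrt3$, we find
\[
\int_K(z-\bar z)^2\ge\frac{(\int_Ku)^2}{|K|\int_Ku^2}\int_Kz^2\ge\frac{4\pi}{2\sqrt3\,\lambda}\int_Kz^2.
\]
Reflecting $K$ across $OM$ gives an equilateral triangle of side $2/\sqrt3$, so $\int_K|\nabla z|^2\ge\frac{4\pi^2}3\int_K(z-\bar z)^2$. Moreover $\lambda<6$, because $P_0$ contains the unit disk. Therefore
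\[
\int_K|\nabla z|^2\ge\frac{8\pi^3}{3\sqrt3\,\lambda}\int_Kz^2\ge\frac{47}{36}\,\lambda\int_Kz^2.
\]
Thus $Q_K$ is coercive on the orthogonal complement of $u$. In general, write $z=z_0+su$ with $\int_Kuz_0=0$, and apply Young's inequality to the cross term.
\end{proof}

\section{First and second variation of the energy}
Let $\xi$ be a smooth $\Gamma$-periodic vector field, which need not be normal to the edges. Put $G:=D\xi$, so that $G_{ij}=\partial_j\xi_i$, and assume $\|G\|_\infty\le\frac12$. Then $\Phi(x):=x+\xi(x)$ is a diffeomorphism of $\R^2$. For $\varphi\in H^1(\R^2)$ and $\psi=\varphi\circ\Phi$, a change of variables gives
\begin{align}\label{change}
\int(|\nabla\varphi|^2-\lambda\varphi^2)=\int(A\nabla\psi\cdot\nabla\psi-\lambda J\psi^2),
\end{align}
where $J=\det(I+G)=1+\tr G+\det G$ and $A=J(I+G)^{-1}(I+G)^{-T}$. By the Cayley-Hamilton identity $(\tr G)G-G^2=(\det G)I$, we have $A=I+A_1+A_2+O(|G|^3)$ with
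\[
A_1=(\tr G)I-G-G^T,\qquad A_2=GG^T-(\det G)I.
\]
For $w\in\W$ we define
\begin{align*}
L(w)&:=\int_\T(A_1\nabla u\cdot\nabla w-\lambda\,uw\tr G)\,dx,\\
\B(w)&:=Q(w)+2L(w)+\int_\T(A_2\nabla u\cdot\nabla u-\lambda u^2\det G)\,dx.
\end{align*}
Note that $\B$ involves $\xi$ only through its gradient. We first show that the honeycomb is stationary.

\begin{proposition}\label{first}
We have $L(u)=0$. Consequently, for $w\in\W$ and $v=u+w$,
\begin{align}\label{expansion}
\int_\T(A\nabla v\cdot\nabla v-\lambda Jv^2)\,dx=2Q(u,w)+\B(w)+\mathcal R,
\end{align}
where $|\mathcal R|\le C\|G\|_\infty\sum_P\big(\|w\|^2_{H^1(P)}+\|G\|^2_{L^\infty(P)}\big)$.
\end{proposition}
\begin{proof}
Consider the stress tensor
\[
S:=(|\nabla u|^2-\lambda u^2)I-2\nabla u\otimes\nabla u.
\]
It is quadratic in $\nabla u$, so by \eqref{g} its two traces on an edge agree, and $S\in W^{1,1}(\T)$. The equation for $u$ gives $\dv S=0$. Hence $L(u)=\int_\T S:G=0$. To get \eqref{expansion}, insert the expansions of $A$ and $J$ and use $Q(u)=L(u)=0$. On each $P$ the remaining terms are bounded by a multiple of $\gamma\|w\|^2_{H^1(P)}+\gamma^2\|w\|_{H^1(P)}+\gamma^3$, where $\gamma=\|G\|_{L^\infty(P)}$.
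\end{proof}

Next we identify the second variation.

\begin{lemma}\label{second}
If $w\in\V$, then $\B(w)=Q(w-\xi\cdot\nabla u)$.
\end{lemma}
\begin{proof}
Let $p:=\xi\cdot\nabla u$ and $a:=\xi_2\partial_1u-\xi_1\partial_2u$. Both belong to $\V$. Since $\nabla p=G^T\nabla u+(D^2u)\xi$ and $\Delta u=-\lambda u$, in each hexagon we have
\[
A_1\nabla u+\nabla p=(\tr G)\nabla u-G\nabla u+(D^2u)\xi=-\lambda u\xi+(\partial_2a,-\partial_1a).
\]
Therefore, for $w\in\V$,
\begin{align}\label{Lw}
L(w)+Q(p,w)=-\lambda\int_\T\dv(uw\xi)\,dx+\int_\T(\partial_1w\,\partial_2a-\partial_2w\,\partial_1a)\,dx=0,
\end{align}
because $u$ vanishes on the edges and Lemma \ref{basic}(2) applies.

It remains to show that $\B(0)=Q(p)$. By \eqref{Lw}, this is the same as $\B(0)+L(p)=0$. The Cayley-Hamilton identity gives $A_2q\cdot q+A_1q\cdot G^Tq=0$ for every $q\in\R^2$. Hence
\begin{align*}
\B(0)+L(p)&=\int_\T\big(A_1\nabla u\cdot(D^2u)\xi-\lambda\,up\tr G-\lambda u^2\det G\big)\,dx\\
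&=\frac12\int_\T\big((\xi\cdot\nabla)S\big):G\,dx-\lambda\int_\T u^2\det G\,dx.
\end{align*}
Testing $\dv S=0$ with the field $(\xi\cdot\nabla)\xi$ gives $\int_\T S:(\xi\cdot\nabla)G=-\int_\T S:G^2$. Integrating by parts, we then obtain
\[
\int_\T\big((\xi\cdot\nabla)S\big):G\,dx=-\int_\T S:\big((\tr G)G-G^2\big)\,dx=-\int_\T\det G\,\tr S\,dx.
\]
Since $\tr S=-2\lambda u^2$, we conclude that $\B(0)+L(p)=0$.
\end{proof}

\section{Stability of the hexagonal configuration}
Let $R$ be the rotation by $\pi/3$, and let $\rho$ be the reflection in the line $OV$. For $v\in H^1(P_0)$ and $j\in\mathbb Z/6\mathbb Z$, we define functions on $K$ by
\[
e_j:=\frac{v\circ R^j+v\circ R^j\rho}2,\qquad o_j:=\frac{v\circ R^j-v\circ R^j\rho}2,\qquad\bar e:=\frac16\sum_je_j.
\]
Thus $e_j$ and $o_j$ are the even and odd parts of $v$ at the $j$-th corner of the hexagon, and $o_j=0$ on $OV$. We have
\begin{align}\label{split}
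Q_{P_0}(v)=12\,Q_K(\bar e)+2\sum_j\big(Q_K(e_j-\bar e)+Q_K(o_j)\big),\qquad\int_{P_0}uv=12\int_Ku\bar e.
\end{align}
Let $f_j$ be the trace of $v\circ R^j-\bar e$ on $OM$. Since $\rho=R$ on $OM$, on this leg we have
\begin{align}\label{traces}
e_j-\bar e=\frac{f_j+f_{j+1}}2,\qquad o_j=\frac{f_j-f_{j+1}}2,\qquad\sum_jf_j=0,
\end{align}
and consequently
\begin{align}\label{center}
\sum_j\big(3o_j^2-(e_j-\bar e)^2\big)=\sum_j(f_j^2-2f_jf_{j+1})=:q(f).
\end{align}
The eigenvalue of the form $q$ on the $m$-th discrete Fourier mode is $1-2\cos(m\pi/3)$, which equals $-1,0,2,3$ for $m=0,\pm1,\pm2,3$. Hence we have the discrete Wirtinger inequality $q(f)\ge0$ when $\sum_jf_j=0$. Equality holds exactly when $f_j=t\cdot R^j(1,0)$ for some $t\in\R^2$.

With $c_0$ from Lemma \ref{sym}, we define a functional with values in $[0,\infty]$ by
\begin{align*}
\Cc(v):=c_0\|\bar e\|^2_{H^1(K)}+2\sum_j\int_K\Big(X^2\Big|\nabla\frac{e_j-\bar e}X\Big|^2+Y^2\Big|\nabla\frac{o_j}Y\Big|^2\Big)dx+\frac2{\sqrt3}\int_{OM}\kappa\,q(f)\,ds.
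\end{align*}
By translation, $\Cc$ is defined on $H^1(P)$ for every $P$. We also set
\[
t_P(v):=2\int_P(x-c_P)\,uv\,dx\in\R^2,\qquad r_P(v):=v_P+t_P(v)\cdot\nabla u\in H^1(P).
\]
Integration by parts gives $t_P(t\cdot\nabla u)=-t$ for constant $t$. So $r_P(v)$ is what remains of $v_P$ after its translation part is removed, and $t_P(r_P(v))=0$.

\begin{lemma}\label{kernel}
The functional $\Cc$ is weakly lower semicontinuous on $H^1(P)$. It is unchanged when $t\cdot\nabla u$ is added to its argument, and it vanishes only on the functions $t\cdot\nabla u$, $t\in\R^2$. For every $\eta>0$ there is $C_\eta>0$ such that every $v\in H^1(P)$ satisfies, with $r=r_P(v)$,
\begin{align}\label{ehrling}
\|r\|^2_{L^2(P)}+\|r\|^2_{L^2(\partial P)}\le\eta\|r\|^2_{H^1(P)}+C_\eta\,\Cc(v).
\end{align}
\end{lemma}
\begin{proof}
Take $P=P_0$. Exhausting $K$ and the interior of $OM$ by compact sets, we see that $\Cc$ is a supremum of continuous nonnegative quadratic forms. Hence it is weakly lower semicontinuous.

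For $v=t\cdot\nabla u$ we have $\bar e=0$, each $e_j$ is a constant multiple of $X$, each $o_j$ is a constant multiple of $Y$, and $f_j=-Y\,t\cdot R^j(1,0)$ on $OM$. So this function lies in the kernel of each nonnegative form appearing in $\Cc$, which proves the invariance. Conversely, let $\Cc(v)=0$. Then $\bar e=0$, $e_j=\alpha_jX$ and $o_j=\beta_jY$ with constants $\alpha_j,\beta_j$, and $q(f)=0$. As $X=\sqrt3\,Y$ on $OM$, it follows that $f_j=-Y\,t\cdot R^j(1,0)$ for a constant vector $t$. After subtracting $t\cdot\nabla u$ we may assume $f=0$, and then \eqref{traces} gives $\alpha_j=\beta_j=0$.

Suppose that \eqref{ehrling} fails for some $\eta$. Then there are $r_n$, bounded in $H^1(P)$, with $t_P(r_n)=0$, $\|r_n\|^2_{L^2(P)}+\|r_n\|^2_{L^2(\partial P)}=1$ and $\Cc(r_n)\to0$. By compactness of the embedding and of the trace, a weak limit $r$ is nonzero. But $\Cc(r)=0$ and $t_P(r)=0$ force $r=0$, a contradiction.
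\end{proof}

The following inequality is the core of the paper.

\begin{theorem}\label{core}
With $\Lambda$ from Lemma \ref{sym}, every $v\in\V$ satisfies
\begin{align}\label{coreineq}
Q(v)+\Lambda\sum_P\Big(\int_Puv\,dx\Big)^2\ge\sum_P\Cc(v_P).
\end{align}
\end{theorem}
\begin{proof}
The left side is continuous and the right side is lower semicontinuous. By Lemma \ref{basic}(1), we may therefore assume that $v$ vanishes near all vertices and centers. In \eqref{split}, apply Lemma \ref{sym} to $\bar e$, \eqref{pe} to $e_j-\bar e$, and \eqref{po} to $o_j$. By \eqref{center}, the integrals over $OM$ add up to the last term of $\Cc$. On $MV$ we use $\sum_j(e_j-\bar e)^2\le\sum_je_j^2$. For each hexagon this gives
\begin{align}\label{cell}
Q_P(v)+\Lambda\Big(\int_Puv\,dx\Big)^2\ge\Cc(v_P)+\frac2{\sqrt3}\sum_j\int_{MV}\kappa\,(3o_j^2-e_j^2)\,ds.
\end{align}

We sum \eqref{cell} over $P$ and group the last terms by vertices. Let $P_1,P_2,P_3$ be the hexagons at a vertex, with indices taken modulo $3$, and fix a distance from the vertex. Let $a_i$ be the trace of $v_{P_i}$ at that distance along the edge shared with $P_{i+1}$. Since $v\in\V$, the trace of $v_{P_i}$ at the same distance along the edge shared with $P_{i-1}$ is $-a_{i-1}$. So the even and odd parts at this corner of $P_i$ are $\frac12(a_i-a_{i-1})$ and $\pm\frac12(a_i+a_{i-1})$. The weight $\kappa$ is the same for the three corners, and
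\begin{align}\label{vertex}
\frac14\sum_{i=1}^3\big(3(a_i+a_{i-1})^2-(a_i-a_{i-1})^2\big)=(a_1+a_2+a_3)^2\ge0.
\end{align}
Hence the last terms in \eqref{cell} have a nonnegative sum, and \eqref{coreineq} follows.
\end{proof}

For $v\in\V$ and $P\sim P'$, let $\nu$ point from $P$ to $P'$. By \eqref{g}, on the common edge we have
\[
r_P(v)+r_{P'}(v)=-g\,\big(t_P(v)-t_{P'}(v)\big)\cdot\nu.
\]
Hence \eqref{korn} yields
\begin{align}\label{tdiff}
\sum_{P\sim P'}|t_P(v)-t_{P'}(v)|^2\le C\sum_P\|r_P(v)\|^2_{L^2(\partial P)}.
\end{align}
We can now prove the two spectral statements from the introduction.

\begin{proof}[Proof of Theorem \ref{stable}]
The inequality $Q(v)\ge0$ follows from \eqref{coreineq}. If $Q(v)=0$, then $\Cc(v_P)=0$ for every $P$, so $r_P(v)=0$ by Lemma \ref{kernel}. By \eqref{tdiff}, the vector $t_P(v)$ does not depend on $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
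We first claim that $Q$ is not negative definite on any $k$-dimensional subspace $\mathcal N\subset\V$. Otherwise $u\notin\mathcal N$, since $Q(u)=0$. The space $\mathcal N+\R u$ then has dimension $k+1$, so it contains some $v=w+cu\ne0$, with $w\in\mathcal N$, such that $\int_Puv=0$ for all $P$. By \eqref{green} and Theorem \ref{stable}, $Q(w)=Q(v)\ge0$. Hence $w=0$, and the orthogonality gives $c=0$, a contradiction.

Now suppose that $\lambda_1(D_i)<\lambda$ for all $i$, and choose $\varphi_i\in C_c^\infty(D_i)$ with $Q(\varphi_i)<0$. As $D_i$ contains no vertex, the edges cut out a relatively closed one-dimensional submanifold of $D_i$ without boundary. As $D_i$ is simply connected, every closed curve in $D_i$ transverse to this submanifold crosses it an even number of times. So there is a function $s_i$ with values $\pm1$, locally constant on $D_i$ minus the edges, which changes sign across each edge. The functions $s_i\varphi_i$ belong to $\V$, have disjoint supports, and satisfy $Q(s_i\varphi_i)=Q(\varphi_i)<0$. Their span contradicts the claim.
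\end{proof}

\begin{remark}
The claim says that the Dirichlet integral on $\V$ has at most $k-1$ eigenvalues below $\lambda$. The restrictions of $u$ to the $k$ hexagons span a subspace of $\V$ on which $Q$ vanishes. Hence $\lambda$ is exactly the $k$-th eigenvalue, and its eigenfunction $u$ has $k$ nodal domains. This is the Courant sharpness mentioned in the introduction.
\end{remark}

\section{Local minimality uniformly in the number of cells}
Two difficulties separate Theorem \ref{core} from Theorem \ref{main}. The form $Q$ has no spectral gap that is uniform in $k$, and a competitor does not define an element of $\V$, since its triple points can move. We treat the first by measuring translations only through their differences, as is usual in the stability theory of crystal lattices \cite{EM}. We treat the second by a Hardy inequality of Aharonov-Bohm type, as in Laptev-Weidl \cite{LW}.

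In this section $\delta$ denotes positive quantities that depend only on $\eps$ and tend to $0$ with $\eps$. They may change from line to line. We write $P^-$ and $P^+$ for the hexagons concentric and homothetic to $P$ with inradii $1-3\eps$ and $1+\eps$.

\begin{proof}[Proof of Theorem \ref{main}]
Put $\E:=\sum_P(\lambda_1(D_P)-\lambda)$.

\medskip
\textit{Step 1. Reduction to cells with almost optimal eigenvalue.}
If $P'$ is $d\ge1$ steps away from $P$ in the honeycomb, then $|\sigma_P-\sigma_{P'}|\le d\eps$. The distance from $P^-$ to $P'$ is $3\eps$ if $d=1$, and it is at least $d/C$ if $d\ge2$. So for small $\eps$, the set $P^-+\sigma_P$ misses $P'+\sigma_{P'}+B_\eps$ for all $P'\ne P$. Whenever $\lambda_1(D_P)>\lambda_1(P^-)$, we may thus replace $D_P$ by $P^-+\sigma_P$. This preserves \eqref{close} and strictly decreases $\E$. It therefore suffices to prove the theorem, including the equality case, under the assumption
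\[
\lambda_1(D_P)\le(1-3\eps)^{-2}\lambda\qquad\mbox{for all $P$}.
\]
Let $\varphi_P\ge0$ be a first eigenfunction of $D_P$ with $\int\varphi_P^2=1$, extended by zero and chosen periodically. Then $\varphi_P(\cdot+\sigma_P)\in H^1_0(P^+)$, and its Dirichlet integral is at most $\lambda_1(P^+)+C\eps$. The gap between the first two eigenvalues of $P^+$ gives
\begin{align}\label{near}
\|\varphi_P(\cdot+\sigma_P)-u\mathbf 1_P\|_{H^1(\R^2)}\le\delta.
\end{align}

\medskip
\textit{Step 2. Choice of the variation field.}
Let $\tau_P:=\int(y-c_P)\varphi_P^2\,dy$ be the displacement of the barycenter. By \eqref{near}, $|\tau_P-\sigma_P|\le\delta$, so $|\tau_P-\tau_{P'}|\le\delta$ for $P\sim P'$. Fix a smooth partition of unity $(\beta_P)_{P\in\mathcal P}$ made of translates of one function, with $\beta_P$ supported in $P+B_{1/2}$. Set
\[
\xi:=\sum_{P\in\mathcal P}\tau_P\beta_P,\qquad\Phi(x):=x+\xi(x),\qquad\psi_P:=\varphi_P\circ\Phi.
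\]
On $P+B_{1/2}$ we have $\xi-\tau_P=\sum_{P':P'\sim P}(\tau_{P'}-\tau_P)\beta_{P'}$. In particular $\|G\|_\infty\le\delta$, and $\Phi-\sigma_P$ is $\delta$-close to the identity in $C^1(P+B_{1/2})$. Since $\Phi^{-1}$ is $2$-Lipschitz, \eqref{close} and \eqref{near} imply
\begin{align}\label{near2}
\mathrm{supp}\,\psi_P\subset P+B_\delta,\qquad\|\psi_P-u\mathbf 1_P\|_{H^1(\R^2)}\le\delta.
\end{align}
Following a device of Conti-Terracini-Verzini \cite{CTV}, we define $v\in\W$ by
\[
v:=\psi_P-\sum_{P'\in\mathcal P\setminus\{P\}}\psi_{P'}\quad\mbox{in $P$},\qquad\mbox{and we put }w:=v-u.
\]
The size of the perturbation is measured by
\[
\Theta:=\sum_{P\sim P'}|\tau_P-\tau_{P'}|^2,\qquad N^2:=\|w\|^2_{H^1(\T)}+\Theta,\qquad n_P^2:=\sum_{P'}\big(\|w\|^2_{H^1(P')}+|\tau_{P'}-\tau_P|^2\big),
\]
where the last sum runs over $P$ and its six neighbors. Then
\begin{align}\label{np}
n_P\le\delta,\qquad\sum_Pn_P^2\le CN^2,\qquad\|\xi-\tau_P\|_{W^{1,\infty}(P)}\le Cn_P.
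\end{align}

\medskip
\textit{Step 3. Expansion of the energy.}
The functions $\psi_P$ vanish outside pairwise disjoint sets. Hence, by \eqref{change}, $\E$ is the left side of \eqref{expansion}. On the edge between $P$ and $P'$ we have
\begin{align}\label{mismatch}
w_P+w_{P'}=-2\sum_{P''\in\mathcal P\setminus\{P,P'\}}\psi_{P''}\le0.
\end{align}
So $Q(u,w)\ge0$ by \eqref{green}, and Proposition \ref{first} gives
\begin{align}\label{EB}
\E\ge\B(w)-\delta N^2.
\end{align}
By Young's inequality, $\B(w)\ge\frac12\|\nabla w\|^2_{L^2(\T)}-C(\|w\|^2_{L^2(\T)}+\Theta)$. Hence
\begin{align}\label{garding}
N^2\le2\E+\delta N^2+C\big(\|w\|^2_{L^2(\T)}+\Theta\big).
\end{align}

\medskip
\textit{Step 4. Cutting out the vertices.}
By \eqref{near2}, there is $\delta_0$, depending only on $\eps$ and tending to $0$ with $\eps$, such that the right side of \eqref{mismatch} vanishes at distance greater than $\delta_0$ from the vertices. Let $(s,\vartheta)$ be polar coordinates around a vertex. On almost every circle with $\delta_0<s<\sqrt{\delta_0}$, the function $w$ is in $H^1$ on each of the three arcs and changes sign across each of the three edges. After we change its sign on the middle arc, it becomes an $H^1$ function on an interval of length $2\pi$ with opposite end values. Therefore
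\begin{align}\label{hardy}
\int_0^{2\pi}w^2d\vartheta\le4\int_0^{2\pi}(\partial_\vartheta w)^2d\vartheta.
\end{align}
Let $\chi$ equal $0$ within distance $\delta_0$ of the vertices, equal $2\log(s/\delta_0)/|\log\delta_0|$ in the annuli above, and equal $1$ elsewhere. Then $z:=\chi w$ belongs to $\V$. By \eqref{hardy},
\[
\int_\T w^2|\nabla\chi|^2dx\le\frac{16}{|\log\delta_0|^2}\int_\T|\nabla w|^2dx,
\]
so $\|\nabla z\|_{L^2(\T)}\le(1+\delta)\|\nabla w\|_{L^2(\T)}$. The difference $z-w$ is supported in the disks of radius $\sqrt{\delta_0}$ around the vertices. H\"older's inequality and the embedding $H^1(P)\subset L^4(P)$ then give
\begin{align}\label{zw}
\|z-w\|_{L^2(P)}\le\delta n_P.
\end{align}
The $H^1$ norm of $u$ on each of these disks is at most $\delta$. With \eqref{np}, this gives $|L(z-w)|\le\delta N^2$. Altogether $\B(z)\le\B(w)+\delta N^2$. Put
\[
h:=z-\xi\cdot\nabla u\in\V.
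\]
By Lemma \ref{second} and \eqref{EB},
\begin{align}\label{Qh}
Q(h)=\B(z)\le\E+\delta N^2.
\end{align}

\medskip
\textit{Step 5. The constraints.}
The normalization of $\varphi_P$ and the definition of $\tau_P$ read
\[
\int J\psi_P^2\,dx=1,\qquad\int J\psi_P^2\,(x-c_P+\xi-\tau_P)\,dx=0.
\]
At a point of $P'\ne P$ where $\psi_P>0$, we have $w=-\psi_P-u$, so $\psi_P\le|w|$. Hence replacing $\psi_P^2$ by $v^2\mathbf 1_P$ changes these integrals by $O(n_P^2)$. We expand them using $v=u+w$, \eqref{np}, $\int_Pu^2=1$ and $\int_P(x-c_P)u^2=0$. The result is
\begin{align*}
\int_P(2uw+u^2\dv\xi)\,dx&=O(n_P^2),\\
\int_P\big((x-c_P)(2uw+u^2\dv\xi)+u^2\xi\big)\,dx&=\tau_P+O(n_P^2).
\end{align*}
After an integration by parts, the left sides are $2\int_Pu(w-\xi\cdot\nabla u)$ and $t_P(w-\xi\cdot\nabla u)$. By \eqref{np} and \eqref{zw}, we obtain
\begin{align}\label{constraints}
\Big|\int_Puh\,dx\Big|+|t_P(h)-\tau_P|\le\delta n_P.
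\end{align}

\medskip
\textit{Step 6. Conclusion.}
Write $r_P:=r_P(h)$. In $P$ we have
\begin{align}\label{rP}
r_P=z-(\xi-t_P(h))\cdot\nabla u.
\end{align}
Since $u\in H^2(P)$, it follows from \eqref{np} and \eqref{constraints} that $\sum_P\|r_P\|^2_{H^1(P)}\le CN^2$. By Theorem \ref{core}, \eqref{Qh} and \eqref{constraints}, we have $\sum_P\Cc(h_P)\le\E+\delta N^2$. So for every $\eta>0$, \eqref{ehrling} gives
\begin{align}\label{rsum}
\sum_P\big(\|r_P\|^2_{L^2(P)}+\|r_P\|^2_{L^2(\partial P)}\big)\le C\eta N^2+C_\eta(\E+\delta N^2).
\end{align}
By \eqref{tdiff} and \eqref{constraints},
\[
\Theta\le C\sum_P\|r_P\|^2_{L^2(\partial P)}+\delta N^2.
\]
By \eqref{rP}, \eqref{zw}, \eqref{constraints} and the formula for $\xi-\tau_P$ in Step 2,
\[
\|w\|^2_{L^2(\T)}\le C\sum_P\|r_P\|^2_{L^2(P)}+C\Theta+\delta N^2.
\]
Inserting these two bounds and \eqref{rsum} into \eqref{garding}, we arrive at
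\[
N^2\le(C\eta+C'_\eta\delta)N^2+C'_\eta\,\E,
\]
where $C'_\eta>0$ depends only on $\eta$. We first choose $\eta$ with $C\eta\le\frac14$, and then $\eps$ with $C'_\eta\delta\le\frac14$. Neither choice depends on $\Gamma$. We conclude that
\begin{align}\label{final}
\E\ge\frac{N^2}{2C'_\eta}\ge0,
\end{align}
which proves \eqref{mainineq}.

If $\E=0$, then $N=0$. So all the $\tau_P$ equal one vector $\tau$, we have $\Phi(x)=x+\tau$, and $v=u$. Thus $\varphi_P>0$ almost everywhere in $P+\tau$, and $D_P$ contains $P+\tau$ up to a null set. The sets $D_P$ are disjoint and the sets $P+\tau$ tile the plane, so the equality statement follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
Choose $\Gamma$ so that the $\Gamma$-translates of $\F\cup\F'$ are pairwise disjoint. Keep the sets $D_P$ for $P\in\F$, put $D_P:=P^-$ for $P\in\F'$, extend these choices periodically, and put $D_P:=P$ for all other hexagons. This is a $\Gamma$-periodic partition satisfying \eqref{close} with $\sigma_P=0$. Since $\lambda_1(P^-)=(1-3\eps)^{-2}\lambda\le(1+7\eps)\lambda$ for $\eps<\frac1{50}$, the first assertion follows from \eqref{mainineq}. If the given sets lie in $\bigcup_{P\in\F}\overline P$, we can take $D_P:=P$ also for $P\in\F'$, and the second assertion follows.
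\end{proof}

\end{document}
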